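\documentclass[11pt, a4paper]{amsart}

\usepackage{amsmath,amsthm,amssymb,fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainth}{Theorem}
\renewcommand{\themainth}{\Alph{mainth}}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{fact}[theorem]{Fact}

\numberwithin{equation}{section}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}
\title{On the Hausdorff dimension of degenerating Julia sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every meromorphic family $(f_t)$ of rational functions, we show that
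the Hausdorff dimension of the Julia set of $f_t$, multiplied by
$\log(1/|t|)$, has a limit as $t\to0$. If the Berkovich Julia set of the
family consists of classical points, the limit is its Hausdorff dimension,
which we prove to be finite and positive. Otherwise the limit is infinite.
Nothing is assumed about the critical orbits. A main step is a convergence
theorem for formal orbits. It also shows that the Green function of a family
of polynomials vanishes identically near the puncture along any marked point
in the Berkovich Julia set.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $\bC(\{t\})$ be the field of germs of meromorphic functions at $t=0$.
A \emph{meromorphic family} is an element $f\in\bC(\{t\})(z)$ of degree
$d>1$. For small $t\neq0$ it specializes to a complex rational function
$f_t$ of degree $d$, with Julia set $J(f_t)$.

Let $\bL$ be the completion of the field of Puiseux series over $\bC$, with
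the absolute value $\|\cdot\|$ normalized by $\|t\|=e^{-1}$. We keep $|\cdot|$
for the Euclidean absolute value. The family $f$ also acts on the Berkovich
projective line $\sP^1$ over $\bL$, where it has a Julia set $\sJ(f)$. The
points of $\bP^1(\bL)\subset\sP^1$ are called classical. We set
\begin{gather*}
\delta(f):=\begin{cases}
\dim_H\sJ(f)&\text{if }\sJ(f)\subset\bP^1(\bL),\\
+\infty&\text{otherwise},
\end{cases}
\end{gather*}
where the Hausdorff dimension is taken in the chordal metric of $\bP^1(\bL)$.

\subsection{Dimensions under degeneration}
The action on $\sP^1$ governs several limits as $t\to0$. This is known for the
maximal entropy measure of $f_t$ (DeMarco--Faber \cite{DF14}), for its Lyapunov
exponent (Favre \cite{Favre20}), and for rescaling limits (Kiwi \cite{Kiwi15}).
Roy \cite{Roy26} has studied when the Julia sets themselves converge in the
hybrid topology.

For Kleinian groups the Hausdorff dimension has been added to this list.
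Extending a computation of McMullen \cite{McM98}, Dang--Mehmeti \cite{DM24}
considered meromorphic families of Schottky groups whose limit over $\bC((t))$
is again a Schottky group. They proved that the dimension of the limit set is
asymptotic to $s_0/\log(1/|t|)$, where $s_0$ is the dimension of the
non-archimedean limit set. See also Courtois--Guilloux \cite{CG24} and
Li--Matheus--Pan--Tao \cite{LMPT}.

We solve the corresponding problem for Julia sets, on which we know of no
earlier general result. The difficulty that has no counterpart for Schottky
groups is that $\sJ(f)$ may contain critical points, with infinite orbits.
The dimension is real analytic on hyperbolic components \cite{Ruelle82}, but
it equals $2$ on a dense subset of the bifurcation locus
\cite{Shishikura98,McM00}. As a result, a perturbation of $f_t$ smaller than
every power of $t$ can raise the dimension from nearly $0$ to $2$
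(Subsection \ref{sec:sharp}). So no upper bound can follow from a
semicontinuity argument alone.

\subsection{Main result: the asymptotics of the dimension}

\begin{mainth}\label{th:A}
For every meromorphic family $f$ of degree $>1$,
\begin{gather}
\lim_{t\to0}\ \dim_HJ(f_t)\cdot\log\frac1{|t|}=\delta(f).\label{eq:main}
\end{gather}
More precisely, exactly one of the following cases occurs.

$(i)$ $\sJ(f)$ contains no periodic point of type II. Then
$\sJ(f)\subset\bP^1(\bL)$ and $0<\delta(f)<+\infty$. There is $r_0>0$ such that
the family is $J$-stable on $\{0<|t|<r_0\}$ and satisfies there
\begin{gather}
\dim_HJ(f_t)\le\frac{\delta(f)}{\log(r_0/|t|)}.\label{eq:upper}
\end{gather}

$(ii)$ $\sJ(f)$ contains a periodic point of type II, and $\delta(f)=+\infty$.
If $f$ is a polynomial, then moreover $\liminf_{t\to0}\dim_HJ(f_t)>0$.
\end{mainth}

In particular, for polynomials the dimension tends to $0$ if and only if
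$\sJ(f)$ is classical, and the rate is then given by \eqref{eq:main}. For
rational functions in the case (ii), we do not determine the order of
magnitude beyond \eqref{eq:main}. The lower bounds below come from hyperbolic
subsets, so \eqref{eq:main} also holds for the hyperbolic dimension of $f_t$.

For polynomials, the inclusion $\sJ(f)\subset\bP^1(\bL)$ in the case (i) is due
to Trucco \cite{Trucco14}. For rational functions, the preperiodicity of type II
Julia points is in \cite{DF16}, and rests on Benedetto's work \cite{Ben05} on
wandering domains.

\subsection{Marked points in the Berkovich Julia set}
The upper bound \eqref{eq:upper} requires control of the critical orbits on a
disk of parameters that does not shrink with the number of iterations. This
is provided by our second result.

\begin{mainth}\label{th:B}
Let $f$ be a meromorphic family having an attracting fixed point in
$\bP^1(\bL)$, with immediate basin $A\subset\sP^1$. If
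$a\in\bP^1(\bC(\{t\}))$ lies in $\partial A$, then the maps
$t\mapsto f_t^n(a(t))$, $n\ge0$, form a normal family on some punctured disk
$\{0<|t|<r_0\}$.

If $f$ is a polynomial and $a\in\bC(\{t\})$ lies in $\sJ(f)$, then $a(t)$ is in
the filled-in Julia set of $f_t$ for all small $t\ne0$.
\end{mainth}

In the polynomial case, Favre--Gauthier \cite{FG18}, extending Ghioca--Ye
\cite{GY18}, proved that the Green function of $f_t$ at $a(t)$ tends to $0$
as $t\to0$. Theorem \ref{th:B} says that it is identically zero near $t=0$.
The proof is an infinite version of Thurston's pullback iteration \cite{DH93}.
The iterates stay bounded on a fixed complex disk, and they converge
$t$-adically.

\subsection*{Organization of the paper}
Section \ref{sec:background} collects standard facts. In Section
\ref{sec:pieces} we construct puzzle pieces in the manner of Branner--Hubbard
\cite{BH92}, and in Section \ref{sec:dimension} we use them to study
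$\dim_H\sJ(f)$. Theorem \ref{th:B} is proved in Section \ref{sec:proofB} and
Theorem \ref{th:A} in Section \ref{sec:proofA}. Section \ref{sec:examples}
contains examples.

\section{Background from Berkovich dynamics}\label{sec:background}

General references for this section are \cite{BR10,Ben19}.

\subsection{Conventions}
Set $K:=\bC((t))$, so that $\|K^*\|=e^{\bZ}$. The field $\bM$ of convergent
Puiseux series is algebraically closed and dense in $\bL$. It contains the
finite poles, critical points and periodic points of $f$. A non-zero $x\in\bM$
with $\|x\|=e^{-k}$ satisfies $|x(t)|\asymp|t|^k$ as $t\to0$.

A \emph{base change} is a substitution $t=\tau^N$, followed by renormalizing
$\|\cdot\|$. It divides both sides of \eqref{eq:main} by $N$. Theorems
\ref{th:A} and \ref{th:B} are invariant under base change and under conjugation
by meromorphic families of M\"obius transformations (affine ones, for the
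statements on polynomials). Thus we may assume that finitely many given
elements of $\bM$ are in $\bC(\{t\})$, and that finitely many given elements of
$\|\bL^*\|$ are in $e^\bZ$.

A \emph{disk} is an open or closed Berkovich disk of positive radius in the
affine line, and $\diam$ denotes its radius. Two disks are nested or disjoint.
The Gauss point $\cS_G$ is the boundary point of the closed unit disk.

\subsection{Maps of disks}

\begin{fact}\label{th:disks}
Let $R\in\bL(z)$ be non-constant and have no pole in a disk $D$ of center $a$
and radius $r$. Write $R=\sum_ja_j(z-a)^j$. Then $R(D)$ is a disk of the same
kind, the map $R:D\to R(D)$ has a degree $k\ge1$, and
\begin{gather*}
\diam R(D)=\max_{j\ge1}\|a_j\|r^j=\|a_k\|r^k.
\end{gather*}
Since the residue characteristic is $0$, the disk $D$ contains exactly $k-1$
critical points, counted with multiplicity. If $k=1$, then $R|D$ is a
similarity. The preimage in $D$ of a disk in $R(D)$ is a finite union of disks.

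The function $\log r\mapsto\log\diam R(D)$ is convex and piecewise affine, with
slope $k$. Moreover $R|D$ is Lipschitz with constant $\diam R(D)/\diam D$
(the Schwarz lemma). If $R\in K(z)$ and $a\in K$, then
$\diam R(D)\in r^ke^{\bZ}$.
\end{fact}

\begin{fact}[{see \cite[\S6.3]{Berkovich93}}]\label{th:etale}
If an open disk $D$ contains no critical value of $f$, then each component of
$f^{-1}(D)$ is an open disk of $\sP^1$ that is mapped bijectively onto $D$.
\end{fact}

\subsection{Reductions}
For $u\in\bP^1(\bC)$, let $D_u\subset\sP^1$ be the residue class of $u$.

\begin{fact}\label{th:reduction}
If $f(\cS_G)=\cS_G$, then $f$ has a non-constant reduction $\phi\in\bC(z)$, and
there is a finite set $H\subset\bP^1(\bC)$ with the following properties. As
$t\to0$, $f_t\to\phi$ locally uniformly outside $H$. For $u\in H$ we have
$f(D_u)=\sP^1$. For $u\notin H$, $f$ maps $D_u$ onto $D_{\phi(u)}$ with degree
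$\deg_u\phi$. If $\deg\phi=1$ and $u,\phi(u)\ne\infty$, then
$\|f(z)-\phi(u)\|=\|z-u\|$ whenever $\|z-u\|<1$ is close enough to $1$.
\end{fact}

\begin{fact}\label{th:special}
If $R\in\bC(\{t\})(z)$ maps the closed unit disk onto itself with degree $m$,
then $R(t,z)$ is holomorphic near $\{0\}\times\bC$, and $R(0,\cdot)$ is a
polynomial of degree $m$. Indeed $R=P/Q$, where the coefficients of $P$ and $Q$
are holomorphic at $t=0$ and $Q(0,\cdot)\equiv1$.
\end{fact}

\subsection{Periodic points}

\begin{fact}[{Rivera-Letelier \cite{RL03}; see \cite[Chapters 4, 8, 9]{Ben19}}]
\label{th:periodic}
Every non-classical periodic point in $\sJ(f)$ is of type II. The map $f$ has a
classical fixed point that is attracting or indifferent. The Fatou component of
an indifferent classical fixed point has a non-empty finite boundary, which
consists of periodic type II points of $\sJ(f)$.
\end{fact}

\section{Puzzle pieces}\label{sec:pieces}

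Suppose that $f$ has an attracting classical fixed point. We normalize so that
this point is $\infty$ and
\begin{gather}
e\|z\|\le\|f(z)\|<+\infty\quad\text{for all }z\in\bL\text{ with }\|z\|\ge1.
\label{eq:normal}
\end{gather}
Let $A_0$ be the complement of the closed unit disk in $\sP^1$, and let $A_n$ be
the component of $f^{-n}(A_0)$ containing $\infty$. Then
$\overline{A_n}\subset A_{n+1}$ and $f(\partial A_{n+1})\subset\partial A_n$,
and $A:=\bigcup_nA_n$ is the immediate basin of $\infty$.

The complement of $A_n$ is a finite union of disjoint closed disks with radii in
$\|\bL^*\|$, the \emph{pieces of level $n$}. A piece of level $n+1$ is strictly
contained in a piece of level $n$. For a piece $W$ of level $n$,
\begin{gather}
f^n(W)\text{ contains the closed unit disk}.\label{eq:onto}
\end{gather}
Indeed, $f^n$ sends the boundary point of $W$ to $\cS_G$. Its tangent map there
is surjective, and sends the direction of $\infty$ to the direction of $\infty$.

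A \emph{hole} is a component of $\sP^1\setminus A$, that is, the intersection of
a nested sequence of pieces. It is a closed disk, a classical point, or a type
IV point. Each hole has one boundary point, and these points form the forward
invariant set $\partial A\subset\sJ(f)$.

The next proof follows Benedetto's use of the discreteness of the valuation
\cite{Ben05}.

\begin{lemma}\label{th:holes}
If $\sJ(f)$ contains no periodic type II point, then no hole is a disk.
\end{lemma}

\begin{proof}
Suppose that a hole is a disk, with boundary point $\xi$. The point $f^n(\xi)$
is of type II or III, so it bounds a hole $H_n$ that is again a disk. By Fact
\ref{th:periodic}, $\xi$ is not preperiodic, so the $H_n$ are pairwise
disjoint. Replacing $\xi$ with an iterate, we may assume that no $H_n$ contains
a pole or a critical point. Then $f(H_n)=H_{n+1}$.

After a base change, $H_0$ contains a point $b\in K$, and all finite poles and
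critical points are in $K$. Let $D_n$ be the open disk centered at $f^n(b)$
whose radius is the least element of $e^\bZ$ exceeding $\diam H_n$. Since
$D_n\cap K=H_n\cap K$, the disk $D_n$ contains no pole and no critical point.
So $f|D_n$ is a similarity, with ratio $\|f'(f^n(b))\|\in e^\bZ$, and hence
$f(D_n)=D_{n+1}$. Therefore every point of $D_0$ has a bounded orbit. But $D_0$
is a neighborhood of $\xi\in\partial A$, so it meets $A$. This is a
contradiction.
\end{proof}

\begin{proposition}\label{th:puzzle}
Suppose that $\sJ(f)$ contains no periodic type II point. Then $f$ has an
attracting fixed point, and $\sJ(f)=\partial A=\sP^1\setminus A$. After shifting
the numbering of the levels, the union $V$ of the pieces of level $0$ has the
following properties.
\begin{enumerate}
\item The pieces of level $n$ are the components of $f^{-n}(V)$, and
$\sJ(f)=\bigcap_nf^{-n}(V)$.
\item A piece of level $0$ contains no pole and at most one critical point, and
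this critical point is in $\sJ(f)$.
\item For every piece $W$ there is $k\ge1$ such that $f^k(W)\supset V$.
\end{enumerate}
\end{proposition}

\begin{proof}
The attracting fixed point exists by Fact \ref{th:periodic}. By Lemma
\ref{th:holes} every hole is a single point, so
$\sP^1\setminus A=\partial A=\sJ(f)$. In particular all poles are in $A$. Choose
$N\ge1$ such that $A_N$ contains the poles and the critical points in $A$, and
such that no piece of level $N$ contains two critical points. For $n\ge N$, every
component of $f^{-1}(A_n)$ contains a preimage of $\infty$, so
$f^{-1}(A_n)=A_{n+1}$. Renumber the level $N$ as the level $0$. Then (1) and (2)
hold, and (3) follows from \eqref{eq:onto}.
\end{proof}

\section{The dimension of the Berkovich Julia set}\label{sec:dimension}

In this section $\sJ=\sJ(f)$ contains no periodic type II point, and the levels
are numbered as in Proposition \ref{th:puzzle}. After a base change, the finite
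critical points are in $K$, and the pieces of levels $0$ and $1$ have centers in
$K$ and radii in $e^\bZ$.

\subsection{A potential on disks}
The \emph{depth} of a disk $E$ contained in a piece $V'$ of level $0$ is
$\ell(E):=\log(\diam V'/\diam E)$. Call a closed disk $E\subset V$
\emph{admissible} if it meets $\sJ$. For such a disk set $E_0:=E$, and set
$E_{j+1}:=f(E_j)$ as long as $E_j$ lies in a piece of level $1$. Since $E$ meets
$A$ by Lemma \ref{th:holes}, this process stops at a finite time $n(E)$. For the
same reason,
\begin{gather}
j<k\le n(E)\ \text{ and }\ E_j\cap E_k\ne\emptyset\quad\Rightarrow\quad
E_j\subsetneq E_k,\label{eq:acyclic}
\end{gather}
because $E_k\subset E_j$ would make the process infinite. We call $E_j$
\emph{critical} if it contains a critical point. Set
\begin{gather*}
\Phi(E):=\max_{0\le j\le n(E)}\ell(E_j)\quad\text{and}\quad M:=d^{2d}.
\end{gather*}
Clearly $\Phi(E_j)$ is non-increasing in $j$. The next two lemmas play the role
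of backward contraction \cite{RL07} in complex dynamics.

\begin{lemma}\label{th:lipschitz}
If $E'\subset E$ are admissible, then
\begin{gather*}
\ell(E')-\ell(E)\le\Phi(E')-\Phi(E)\le M\bigl(\ell(E')-\ell(E)\bigr).
\end{gather*}
\end{lemma}

\begin{proof}
For $\tau\in[\ell(E),\ell(E')]$, let $E^\tau$ be the closed disk of depth $\tau$
containing $E'$. As $\tau$ increases, a new term enters the sequence
$(E^\tau_j)_j$ only when the last term becomes equal to a piece of level $1$.
The new term is then a piece of level $0$, and has depth $0$. So
$\tau\mapsto\Phi(E^\tau)$ is continuous and piecewise affine. By Fact
\ref{th:disks}, at all but finitely many $\tau$ its slope is the degree of $f^j$
on $E^\tau$, for an index $j$ realizing the maximum.

It remains to bound this degree by $M$. Suppose that a critical point lies in
both $E^\tau_a$ and $E^\tau_b$, where $a<b<j$. Then
$E^\tau_a\subsetneq E^\tau_b$ by \eqref{eq:acyclic}, so
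$E^\tau_{a+j-b}\subsetneq E^\tau_j$. This contradicts the choice of $j$. Hence
fewer than $2d$ of the disks $E_0^\tau,\dots,E_{j-1}^\tau$ are critical, and the
degree is at most $M$.
\end{proof}

\begin{lemma}\label{th:drop}
Let $E$ be admissible and $n\le n(E)$. If $i$ of the disks $E_0,\dots,E_{n-1}$
are critical, then $\Phi(E)-\Phi(E_n)\ge\max\{0,\,i/(2d)-2\}$.
\end{lemma}

\begin{proof}
We may assume $i>0$. Some critical point $c$ lies in $k\ge i/(2d)$ of these
disks, say $E_{a_1}\subsetneq\dots\subsetneq E_{a_k}$. For $a\in\{a_1,\dots,a_k\}$,
let $\hat E_a$ be the closed disk centered at $c$ of depth
$\lceil\ell(E_a)\rceil$. It has the same points of $K$ as $E_a$.

For two such indices $a<b$, the disk $f^{b-a}(\hat E_a)\subset E_b$ has a center
in $K$ and a radius in $e^\bZ$. So it is contained in $\hat E_b$. Applying
\eqref{eq:acyclic} to $\hat E_a$, we get $\hat E_a\ne\hat E_b$. Hence
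$\ell(E_{a_1})-\ell(E_{a_k})\ge k-2$, and Lemma \ref{th:lipschitz} gives
$\Phi(E)-\Phi(E_n)\ge\Phi(E_{a_1})-\Phi(E_{a_k})\ge k-2$.
\end{proof}

\subsection{Finiteness}

\begin{proposition}\label{th:finite}
We have $\sJ\subset\bL$ and $\dim_H\sJ<+\infty$.
\end{proposition}

\begin{proof}
A \emph{state} is either a piece of level $1$, or an open disk that is centered
at a critical point, has its radius in $e^\bZ$, and lies in a piece of level $1$.
For an open state $S$, we define $\Phi(S)$ by using the closed disk with the same
center and radius. Let $q$ be the number of pieces of level $1$.

{\bfseries (a).} Let $S$ be a state and let $x\in S\cap\sJ$ be non-critical. We
define disks $x\in D\subset E\subset S$, a time $n$, and a new state
$S'\ni f^n(x)$.

If $S$ contains no critical point, set $D=E=S$ and $n=n(E)=1$. Otherwise let $c$
be the critical point in $S$. Let $E$ be the closed disk of center $c$ and radius
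$\|x-c\|$, and let $D$ be the open disk of the same radius containing $x$. Let
$n$ be the least $j\ge1$ such that $j=n(E)$ or $f^j(D)$ contains a critical
point. In both cases $f^n|D$ is a similarity and $\diam f^n(D)=\diam E_n$.

If $n=n(E)$, let $S'$ be the piece of level $1$ containing $f^n(x)$. It is
strictly contained in $E_n$, so $S'\subset f^n(D)$. If $n<n(E)$, set
$S':=f^n(D)$.

We claim that $\ell(E_n)\in\bZ$. In particular, $S'$ is a state. The claim is
clear if $S$ has no critical point. Otherwise each $E_j$ has the center
$f^j(c)\in K$. So if one of $E_0,\dots,E_n$ has its radius in $e^\bZ$, then so
does $E_n$. Suppose that none of them does. Then $E_j\cap K$ lies in the open disk
$C_j$ of center $f^j(c)$ and radius $\diam E_j$. For $j<n$, the disks $C_j$ and
$E_j$ thus contain the same critical points, so $f$ has the same degree on both.
This gives $f^{-1}(C_{j+1})\cap E_j=C_j$. Since $D\cap C_0=\emptyset$, we get
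$f^n(D)\cap K=\emptyset$. But $f^n(D)$ contains a critical point or a piece of
level $1$. This proves the claim.

{\bfseries (b).} Let $\Delta\subset D$ be the disk that $f^n$ maps onto $S'$. We
call $(E,n,S',\Delta)$ a \emph{transition} from $S$. Let $i$ be the number of
critical disks among $E_0,\dots,E_{n-1}$, and set
\begin{gather*}
\tau:=\ell(E)-\ell(S)\ge0,\qquad
\kappa:=\ell(\Delta)-\ell(S)=\tau+\ell(S')-\ell(E_n).
\end{gather*}
The degree $k$ of $f^n$ on $E$ is at most $d^i$. By the claim and Fact
\ref{th:disks}, $\tau\in k^{-1}\bZ$. If $n=n(E)$, then $\kappa\ge\tau+1$. If
$n<n(E)$, then $E$ is not a piece of level $1$, so $\kappa=\tau>0$. In both cases
$\kappa\ge\max\{\tau,d^{-i}\}$.

Lemmas \ref{th:lipschitz} and \ref{th:drop} give
$\Phi(S')\le\Phi(S)+M\kappa-\max\{0,i/(2d)-2\}$. Hence there is $\epsilon>0$,
depending only on $d$, such that
\begin{gather*}
\kappa^*:=\kappa+\frac{\Phi(S)-\Phi(S')}{2M}
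\ge\frac\kappa2+\frac{\max\{0,i/(2d)-2\}}{2M}\ge\epsilon(1+\tau+i).
\end{gather*}

{\bfseries (c).} We count the transitions from $S$ with given values of $i$ and
of $a:=\lfloor\tau\rfloor$. There are at most $d^{2i}$ choices for $\tau$, and
$\tau$ determines $E$. The time $n$ is then determined: it is the smaller of
$n(E)$ and the index of the $(i+1)$-th critical disk. There are at most $q$
choices for $S'$, and at most $d^i$ for $\Delta$. So for a large $\sigma$
independent of $S$,
\begin{gather*}
\sum_{\text{transitions from }S}e^{-\sigma\kappa^*}
\le q\sum_{a,i\ge0}d^{3i}e^{-\sigma\epsilon(1+a+i)}\le\frac12.
\end{gather*}

A chain of $m$ successive transitions starting from a piece $S_0$ of level $1$
defines a disk in $S_0$ of radius $\diam(S_0)e^{-\sum\kappa}$. Since $\Phi\ge0$,
we have $\sum\kappa\ge\sum\kappa^*-\Phi(S_0)/(2M)$. So the sum of the
$\sigma$-th powers of the radii of all these disks is $O(2^{-m})$. They cover
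$\sJ$, except for countably many preimages of critical points. Letting
$m\to\infty$, we see that $\sJ$ has no point of positive diameter and that
$\dim_H\sJ\le\sigma$.
\end{proof}

It follows that $\sJ$ is a Cantor set in $\bL$, and that the radii of the pieces
of level $n$ tend to $0$ uniformly as $n\to\infty$.

\subsection{Approximation by self-similar sets}
A \emph{finite system} on a closed disk $B$, with $\diam B\in\|\bL^*\|$, is a
collection of at least two, and finitely many, disjoint closed disks
$B_j\subsetneq B$, each mapped bijectively onto $B$ by an iterate of $f$. Its
\emph{dimension} is the number $s$ such that $\sum_j(\diam B_j/\diam B)^s=1$.
The attractor of the inverse branches is a self-similar subset of $\sJ$ of
Hausdorff dimension $s$.

\begin{lemma}\label{th:free}
Some piece $B$ contains no critical value of any iterate of $f$.
\end{lemma}

\begin{proof}
The critical orbits in $A$ avoid $V$. So it suffices to show that the orbits of
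the critical points in $\sJ$ are not jointly dense in $\sJ$. Suppose that they
are. Then $\sJ\subset K$. The closure of one of these orbits has interior in
$\sJ$, so by Proposition \ref{th:puzzle}(3) the orbit of a single critical point
$c$ is dense in $\sJ$.

Choose closed disks $B'\subsetneq B''\subset V$ centered at $c$, each having
radius equal to the distance from $c$ to some point of $\sJ$. By the Schwarz
lemma, the radius of any component of $f^{-n}(B')$ or of $f^{-n}(B'')$ is also a
distance between two points of $\sJ$. So it lies in $e^\bZ$.

Since $c$ is recurrent, we can pull $B'$ back $k$ times in succession to a disk
containing $c$. This gives a component $B'_n$ of some $f^{-n}(B')$ on which $f^n$
has degree at least $2^k$. Let $B''_n$ be the component of $f^{-n}(B'')$
containing $B'_n$. By Fact \ref{th:disks},
\begin{gather*}
1<\frac{\diam B''_n}{\diam B'_n}\le\Bigl(\frac{\diam B''}{\diam B'}\Bigr)^{2^{-k}}.
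\end{gather*}
For large $k$ this is impossible for a number in $e^\bZ$.
\end{proof}

The next proof uses the standard passage to first return maps, as in the theory
of infinite conformal systems \cite{MU96}.

\begin{proposition}\label{th:exponent}
Set $\delta:=\dim_H\sJ$. Then $\delta>0$, and the following hold.
\begin{enumerate}
\item For every $s>\delta$, the sum $\sum_W(\diam W)^s$ over all pieces of all
levels converges.
\item For every $s<\delta$, there is a finite system of dimension $>s$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $B$ as in Lemma \ref{th:free}. By a \emph{pullback} we mean a component $B'$
of some $f^{-n}(B)$. It is a piece, and $f^n:B'\to B$ is a similarity. Let
$\delta'$ be the exponent of convergence of $P(s):=\sum_{B'}(\diam B')^s$. Let
$C>1$ be a bound for $\|f'\|$ on $V$. There are $d^n$ pullbacks under $f^n$, each
of radius at least $C^{-n}\diam B$. So $\delta'>0$.

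{\bfseries (a).} By Proposition \ref{th:puzzle}(3), each piece $V_j$ of level $0$
contains a pullback $B_j$. Given a piece $W$ of level $n$ with $f^n(W)=V_j$,
choose a component $B'\subset W$ of $f^{-n}(B_j)$. The Schwarz lemma on $W$ gives
$\diam B_j/\diam B'\le\diam V_j/\diam W$. The pair $(j,B')$ determines $W$. So
$\sum_W(\diam W)^s$ converges whenever $P(s)$ does. This proves (1) with
$\delta'$ in place of $\delta$. Since the pieces of each level cover $\sJ$, it
also shows that $\delta\le\delta'$.

{\bfseries (b).} Let $0<s<s_1<\delta'$. Fix $k\ge1$ with $f^k(B)\supset V$. Every
pullback $B'$ is the image under $f^k$ of a pullback strictly contained in $B$,
of radius at least $C^{-k}\diam B'$. So the part of $P(s_1)$ coming from the
pullbacks strictly contained in $B$ diverges.

Let $B^{(1)},B^{(2)},\dots$ be the domains of the first return map to $B$. They are
disjoint pullbacks, with ratios $\lambda_j:=\diam B^{(j)}/\diam B<1$. Each pullback
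strictly contained in $B$ arises from a unique composition of first return
branches. Hence $\sum_{m\ge1}(\sum_j\lambda_j^{s_1})^m=\infty$, that is,
$\sum_j\lambda_j^{s_1}\ge1$. Then $\sum_j\lambda_j^{s}>1$, and finitely many of
the $B^{(j)}$ form a finite system of dimension $>s$. This proves (2) with
$\delta'$ in place of $\delta$, and shows that $\delta'\le\delta$.
\end{proof}

\section{Proof of Theorem \ref{th:B}}\label{sec:proofB}

We use the normalization \eqref{eq:normal} and the pieces of Section
\ref{sec:pieces}. Periodic type II points are allowed here. We shall prove that
\begin{gather}
\text{the germs }f^n(a),\ n\ge0,\text{ are holomorphic and uniformly bounded on
a common disk.}\label{eq:bounded}
\end{gather}
This implies both assertions. Indeed, for a polynomial we have
$\sJ(f)=\partial A$, and \eqref{eq:normal} is achieved by a homothety.

{\bfseries (a). Compactness.}
Let $X$ be the closure of the orbit of $a$ in $K$. Each point of the orbit is a
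classical point of $\partial A$, so it is a hole. We show that $X$ is compact and
consists of holes (compare \cite{FG18} for polynomials).

From any sequence in the orbit we can extract a subsequence for which there is a
nested sequence of pieces $W_n$, each containing all but finitely many terms.
Suppose that $r:=\lim_n\diam W_n>0$. For large $n$, the interval $(r,\diam W_n]$
misses $e^\bZ$, so the set $W_n\cap K$ does not depend on $n$. Then the hole
$\bigcap_nW_n$ has positive diameter and contains a point of the orbit, which is
impossible. So $r=0$, and the subsequence converges in $K$ to a hole.

By compactness, the radii of the pieces of level $n$ meeting $X$ tend to $0$
uniformly. Renumber the levels so that each piece of level $0$ meeting $X$
contains no pole and at most one critical point, which then belongs to $X$. For
$x,y\in X$, write $x\sim_ny$ if they lie in the same piece of level $n$.

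{\bfseries (b). Coordinates.}
After a base change, identify each piece of level $0$ meeting $X$ with the closed
unit disk, by a coordinate $w=(z-b)/t^k$ with $b\in\bC[t]$ and $k\ge0$. Let
$w_x\in\bC[[t]]$ be the coordinate of $x\in X$.

Let $U$ be a piece of level $1$ meeting $X$. It is mapped onto a piece of level
$0$ with some degree $m$. If $m\ge2$, let $c$ be its critical point, which has
local degree $m$. Choose a similar coordinate $\zeta$ on $U$, centered at $c$ if
$m\ge2$, and let $F(t,\zeta)$ be the expression of $f|U$ in these coordinates.

If $m=1$, set $u:=F$. If $m\ge2$, then by Fact \ref{th:special} we have
$F=w_{f(c)}+\zeta^mh(t,\zeta)$, where $h(0,\cdot)$ is a non-zero constant, and we
set $u:=\zeta h^{1/m}$. In both cases $u$ is holomorphic near $\{0\}\times\bC$,
and is a non-constant affine function of $\zeta$ at $t=0$. So $u$ is a coordinate
on $U$, in which the inclusion of $U$ in its piece of level $0$ takes the form
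\begin{gather*}
w=g_U(t,u)=p_U(t)+t^{e_U}G_U(t,u),\qquad e_U\ge1.
\end{gather*}
Here $p_U$ is holomorphic at $0$, $G_U$ is holomorphic near $\{0\}\times\bC$, and
$G_U(0,\cdot)$ is affine and non-constant. In particular,
\begin{gather}
g_U(t,u)-g_U(t,u')=t^{e_U}(u-u')\bigl(\gamma_U+tQ_U(t,u,u')\bigr)
\label{eq:divided}
\end{gather}
with $\gamma_U\in\bC^*$ and $Q_U$ holomorphic near $\{0\}\times\bC^2$. Each
$x\in X\cap U$ has a coordinate $u_x\in\bC[[t]]$, and
\begin{gather}
w_x=g_U(t,u_x),\qquad
\begin{cases}u_x=w_{f(x)}&\text{if }m=1,\\
u_x^m=w_{f(x)}-w_{f(c)}&\text{if }m\ge2.\end{cases}\label{eq:system}
\end{gather}

Since $U$ has no pole, the pieces of level $n+1$ in $U$ are the components of the
preimages in $U$ of the pieces of level $n$. So for $x,y\in X\cap U$ we have the
following.
\begin{itemize}
\item If $m=1$, then $x\sim_{n+1}y$ if and only if $f(x)\sim_nf(y)$.
\item If $m\ge2$, then $x\sim_{n+1}c$ if and only if $f(x)\sim_nf(c)$.
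\item If $m\ge2$ and $x,y\not\sim_{n+1}c$, then $x\sim_{n+1}y$ if and only if
$f(x)\sim_nf(y)$ and $u_x,u_y$ have the same leading term.
\end{itemize}

Set $\theta:=\|t\|=e^{-1}$. Distinct pieces $U,U'$ in the same piece of level $0$
are disjoint, so
\begin{gather}
\|p_U-p_{U'}\|\ge\theta^{\min\{e_U,e_{U'}\}-1}.\label{eq:apart}
\end{gather}
Fix $\rho>1+\max_U|p_U(0)|$. Choose $r_0>0$ such that each $g_U$ is holomorphic on
$\{|t|\le r_0,\,|u|\le2\rho\}$ and is bounded there by $\rho$. By
\eqref{eq:divided} and \eqref{eq:apart}, we may also require the following for
$0<|t|\le r_0$. Each $g_U(t,\cdot)$ is injective on $\{|u|\le2\rho\}$, and distinct
$U,U'$ in the same piece of level $0$ give disjoint images.

{\bfseries (c). The pullback iteration.}
We construct holomorphic functions $w^n_x$ on $\{|t|<r_0\}$, for $x\in X$ and
$n\ge0$, which are bounded by $\rho$ and satisfy the following for all $x\sim_0y$.
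\begin{quote}
$(*_n)$ If $x\sim_ny$, then $w^n_x=w^n_y$. Otherwise $w^n_x-w^n_y$ has no zero in
$\{0<|t|<r_0\}$, and has the same leading term as $w_x-w_y$.
\end{quote}
Set $w^0_x:=0$. Given the functions $w^n$ and a point $x\in X\cap U$, we imitate
\eqref{eq:system}. If $m=1$, set $u^n_x:=w^n_{f(x)}$. If $m\ge2$, let $u^n_x$ be a
solution of
\begin{gather*}
(u^n_x)^m=w^n_{f(x)}-w^n_{f(c)}.
\end{gather*}
If $x\sim_{n+1}c$, this means $u^n_x=0$. Otherwise, by $(*_n)$, the right hand side
has no zero for $t\neq0$ and has the same leading term as $u_x^m$. So it has a
unique holomorphic $m$-th root with the same leading term as $u_x$, and we take
that root. In all cases $|u^n_x|\le2\rho$, and we set $w^{n+1}_x:=g_U(t,u^n_x)$.

Let us verify $(*_{n+1})$. If $x$ and $y$ lie in distinct pieces of level $1$, it
follows from \eqref{eq:apart} and the choice of $r_0$. If $x,y\in U$, then by
\eqref{eq:divided} and the injectivity of $g_U(t,\cdot)$, it suffices to verify the
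same statement for $u^n_x-u^n_y$ and $u_x-u_y$. This is immediate if $m=1$. For
$m\ge2$ there are four cases, up to exchanging $x$ and $y$.

If $x,y\sim_{n+1}c$, then $u^n_x=u^n_y=0$.

If $x\sim_{n+1}c$ and $y\not\sim_{n+1}c$, then $u^n_x=0$ and $\|u_x\|<\|u_y\|$. The
statement follows from the choice of $u_y^n$.

If $x,y\not\sim_{n+1}c$ and $f(x)\sim_nf(y)$, then $u^n_x=\omega u^n_y$, where the
root of unity $\omega$ is the ratio of the leading terms of $u_x$ and $u_y$. We have
$\omega=1$ exactly when $x\sim_{n+1}y$, and the statement follows.

If $x,y\not\sim_{n+1}c$ and $f(x)\not\sim_nf(y)$, then
$(u^n_x)^m-(u^n_y)^m=w^n_{f(x)}-w^n_{f(y)}$ has no zero for $t\ne0$. So neither does
$u^n_x-u^n_y$. Its leading term is clearly the right one if $u_x$ and $u_y$ have
different leading terms. If they have the same leading term, we use the identity
\begin{gather}
u_x-u_y=\frac{w_{f(x)}-w_{f(y)}}{u_x^{m-1}+u_x^{m-2}u_y+\dots+u_y^{m-1}}
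\label{eq:quotient}
\end{gather}
and the same identity for $u^n_x,u^n_y$. There is no cancellation of leading terms
in the denominators. This completes the induction.

{\bfseries (d). Convergence in $\bC[[t]]$.}
For distinct $x\sim_0y$ in $X$, set
\begin{gather*}
\eta(x,y):=\limsup_{n\to\infty}\Bigl\|\frac{w^n_x-w^n_y}{w_x-w_y}-1\Bigr\|.
\end{gather*}
Let $\Theta\le1$ be the supremum of all the numbers $\eta(x,y)$ and
$\limsup_n\|w^n_x-w_x\|$. We prove that $\Theta\le\theta\Theta$.

Let $x\in X\cap U$. If $m\ge2$ and $x\ne c$, then, since taking $m$-th roots is an
isometry of $1+t\bC[[t]]$,
\begin{gather}
\limsup_{n\to\infty}\|u^n_x/u_x-1\|=\eta(f(x),f(c)).\label{eq:relative}
\end{gather}
Also $u^n_c=u_c=0$. So in all cases $\limsup_n\|u^n_x-u_x\|\le\Theta$, and
\eqref{eq:divided} gives
\begin{gather}
\limsup_{n\to\infty}\|w^n_x-w_x\|\le\theta^{e_U}\Theta\le\theta\Theta.
\label{eq:absolute}
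\end{gather}

Next we show that $\eta(x,y)\le\theta\Theta$, by induction on the least $k$ such
that $x\not\sim_ky$. This $k$ exists since the points of $X$ are holes. The case
$k=1$ follows from \eqref{eq:apart} and the first inequality in
\eqref{eq:absolute}.

Let $k\ge2$, so that $x,y$ lie in the same piece $U$. By \eqref{eq:divided}, it
suffices to prove that
\begin{gather*}
\eta_u:=\limsup_{n\to\infty}\Bigl\|\frac{u^n_x-u^n_y}{u_x-u_y}-1\Bigr\|
\le\theta\Theta.
\end{gather*}
If $m=1$, then $\eta_u=\eta(f(x),f(y))$, and the induction hypothesis applies.

Let $m\ge2$, and assume $\|u_x\|\ge\|u_y\|$. Any disk containing $x$ and $c$ then
contains $y$, so $x\not\sim_kc$. Hence $f(x)\not\sim_{k-1}f(c)$, and
$\eta(f(x),f(c))\le\theta\Theta$ by induction.

If $\|u_y\|<\|u_x\|$, then $\|u_y\|\le\theta\|u_x\|$ and $\|u_x-u_y\|=\|u_x\|$. By
\eqref{eq:relative},
\begin{gather*}
\limsup_n\|u^n_x-u_x\|\le\theta\Theta\|u_x\|,\qquad
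\limsup_n\|u^n_y-u_y\|\le\Theta\|u_y\|\le\theta\Theta\|u_x\|.
\end{gather*}
So $\eta_u\le\theta\Theta$.

If $\|u_y\|=\|u_x\|$, then by symmetry also $\eta(f(y),f(c))\le\theta\Theta$. When
$\|u_x-u_y\|=\|u_x\|$, we conclude by \eqref{eq:relative}. Otherwise $u_x$ and $u_y$
have the same leading term, so $f(x)\not\sim_{k-1}f(y)$. Then \eqref{eq:quotient},
\eqref{eq:relative} and the induction hypothesis give
\begin{gather*}
\eta_u\le\max\bigl\{\eta(f(x),f(y)),\,\eta(f(x),f(c)),\,\eta(f(y),f(c))\bigr\}
\le\theta\Theta.
\end{gather*}

{\bfseries (e). Conclusion.}
We have shown that $\Theta\le\theta\Theta$, so $\Theta=0$. Thus, for every $x\in X$,
each Taylor coefficient of $w^n_x$ is eventually equal to that of $w_x$. Since
$|w^n_x|\le\rho$ on $\{|t|<r_0\}$, Montel's theorem shows that $w_x$ converges on
this disk and is bounded there by $\rho$. Only finitely many coordinates $w$ are
involved, so \eqref{eq:bounded} follows. \qed

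\section{Proof of Theorem \ref{th:A}}\label{sec:proofA}

Finite systems make sense for any $f$, and they persist for small $t$.

\begin{lemma}\label{th:lower}
If $f$ has a finite system of dimension $s$, then
$\liminf_{t\to0}\dim_HJ(f_t)\cdot\log(1/|t|)\ge s$.
\end{lemma}

\begin{proof}
After a base change and a conjugation, $B$ is the closed unit disk, and $B_j$ has a
center $b_j\in\bC[t]$ and the radius $e^{-k_j}$, with an integer $k_j\ge1$. Suppose
that $f^{n_j}(B_j)=B$, and fix $\rho>\max_j|b_j(0)|$. By Fact \ref{th:special}, for
small $t\neq0$ the map $f_t^{n_j}$ has an inverse branch
\begin{gather*}
g_{j,t}(w)=b_j(t)+t^{k_j}\bigl(\alpha_jw+\beta_j+o(1)\bigr),\qquad\alpha_j\ne0,
\end{gather*}
where $o(1)$ is uniform on $\{|w|\le\rho+1\}$ as $t\to0$.

Since the $B_j$ are disjoint, these branches map $\{|w|\le\rho\}$ onto disjoint
subsets of its interior. They are contractions, and
$|g_{j,t}(w)-g_{j,t}(w')|\ge c|t|^{k_j}|w-w'|$ for a constant $c>0$. Their attractor
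lies in a hyperbolic subset of $J(f_t)$. By \cite[Proposition 9.7]{Falconer}, its
dimension is at least the solution $\sigma_t$ of $\sum_j(c|t|^{k_j})^{\sigma_t}=1$.
Finally $\sigma_t\log(1/|t|)\to s$ as $t\to0$.
\end{proof}

\subsection{The case (i)}
Propositions \ref{th:finite} and \ref{th:exponent} show that $\sJ(f)$ is classical
and that $0<\delta(f)<+\infty$. Proposition \ref{th:exponent}(2) and Lemma
\ref{th:lower} give the lower bound in \eqref{eq:main}. It remains to prove the
$J$-stability and \eqref{eq:upper}.

{\bfseries (a).}
Let $w=(z-b_j)/t^{k_j}$ be a coordinate on the piece $V_j$ of level $0$, with
$b_j\in\bC[t]$ and $k_j\ge0$. For $\rho>0$ set
\begin{gather*}
V_j(t):=\{b_j(t)+t^{k_j}w:|w|<\rho\}\subset\bC,\qquad V(t):=\bigcup_jV_j(t).
\end{gather*}
The critical points in $\sJ(f)=\partial A$ satisfy \eqref{eq:bounded}. If a point of
their orbits lies in $V_j$, its coordinate $w$ is holomorphic at $t=0$. By the
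maximum principle, all these coordinates are uniformly bounded on a common disk. So
if $\rho$ is large and $r_0$ is small, then for $0<|t|\le r_0$ the orbits of these
critical points under $f_t$ lie in $V(t)$.

Increasing $\rho$ and then decreasing $r_0$, we may also assume the following for
$0<|t|\le r_0$. The disks $\overline{V_j(t)}$ are disjoint. They contain no other
critical point of $f_t$. Moreover
\begin{gather}
f_t^{-1}\bigl(\overline{V(t)}\bigr)\subset V(t).\label{eq:backward}
\end{gather}
To see \eqref{eq:backward}, let $U$ be a piece of level $1$ mapped onto $V_j$ with
degree $m_U$, and let $\zeta$ be an affine coordinate on $U$ as in Section
\ref{sec:proofB}. By Fact \ref{th:special}, each point of $\overline{V_j(t)}$ has
$m_U$ preimages in a fixed bounded region of the $\zeta$-plane. For small $t$, these
regions are disjoint for distinct $U$ and lie in $V(t)$. The degrees $m_U$ add up to
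$d$, so these are all the preimages.

By \eqref{eq:backward}, we have $J(f_t)\subset f_t^{-n}(V(t))$ for every $n$, and the
orbits of the other critical points avoid $\overline{V(t)}$. So by Montel's theorem
all critical orbits form normal families on $\{0<|t|<r_0\}$, which is the
$J$-stability. Furthermore, no critical value of any $f_t^n$ lies on $\partial V(t)$.

{\bfseries (b).}
We now apply the Schwarz lemma in the parameter $t$, in the spirit of Ransford's use
of Harnack's inequality \cite{Ransford93}. Fix $n\ge1$. For each $j$ and each
$w\in\bC$ with $|w|=\rho$, the equation
\begin{gather*}
f_t^n(z)=b_j(t)+t^{k_j}w
\end{gather*}
has $d^n$ simple roots for every $0<|t|\le r_0$, and they lie in $V(t)$. So the roots
are bounded holomorphic functions of $\tau=t^{1/N}$, where $N=(d^n)!$. Let $Z$ be the
set of all these functions as $j$ and $w$ vary, with the topology of locally uniform
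convergence. For each $\tau\ne0$, evaluation at $\tau$ is a homeomorphism from $Z$
onto the union of Jordan curves $\Gamma_t:=f_t^{-n}(\partial V(t))$.

Regarded as a point of $\bL$, each $z\in Z$ satisfies $f^n(z)\in V$. So it lies in a
piece $W$ of level $n$. Membership in $W$ prescribes finitely many Taylor
coefficients, so the sets $Z\cap W$ form a finite partition of $Z$ into closed sets.
Hence each component of $\Gamma_t$ is contained in the image $\Gamma_{W,t}$ of a
single set $Z\cap W$. Each component of $f_t^{-n}(V(t))$ lies in the convex hull of
its outer boundary curve. So the convex hulls of the sets $\Gamma_{W,t}$ cover
$J(f_t)$.

Let $C$ be a bound for the Euclidean diameter of $V(t)$ on $\{0<|t|\le r_0\}$. It does
not depend on $n$. For $z,z'\in Z\cap W$, the function $z-z'$ is bounded by $C$ and
vanishes at $t=0$ to order at least $-\log\diam W$ in $t$. The Schwarz lemma gives
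\begin{gather*}
|z-z'|\le C\Bigl(\frac{|t|}{r_0}\Bigr)^{-\log\diam W}=C(\diam W)^{\log(r_0/|t|)}.
\end{gather*}

Now let $s>\delta(f)$ and $\sigma:=s/\log(r_0/|t|)$. The sum of the $\sigma$-th powers
of the diameters of the sets in our cover is at most
$C^\sigma\sum_{W\text{ of level }n}(\diam W)^s$. By Proposition
\ref{th:exponent}(1), this tends to $0$ as $n\to\infty$. Hence
$\dim_HJ(f_t)\le\sigma$, and \eqref{eq:upper} follows.

\subsection{The case (ii)}
Here $\delta(f)=+\infty$ by definition. After passing to an iterate and conjugating,
$\cS_G$ is a fixed point in $\sJ(f)$. Let $\phi$ and $H$ be as in Fact
\ref{th:reduction}.

{\bfseries (a).}
Suppose that $\deg\phi\ge2$. Some iterate $\phi^n$ has an expanding invariant Cantor
set on which it is conjugate to a full shift. This set contains infinitely many
pairwise disjoint subshifts of finite type with positive entropy. One of them avoids
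the finite set $\bigcup_{0\le j<n}\phi^{-j}(H)$, so $f_t^n\to\phi^n$ uniformly near
it. It therefore persists as an expanding set for $f_t^n$, with the same entropy and
with derivatives bounded independently of $t$. By Bowen's formula,
$\liminf_{t\to0}\dim_HJ(f_t)>0$. This gives \eqref{eq:main}.

{\bfseries (b).}
Suppose that $\deg\phi=1$. We claim that some $u\in H$ has an infinite orbit under
$\phi$. Otherwise $H$ lies in a finite $\phi$-invariant set $H'$, and after a constant
conjugation $\infty\notin H'$. By Fact \ref{th:reduction}, for small $\epsilon>0$ the
complement of the closed disks of radius $1-\epsilon$ centered at the points of $H'$
is forward invariant. It is a neighborhood of $\cS_G$, which contradicts
$\cS_G\in\sJ(f)$.

If $f$ is a polynomial, then $H\subset\{\infty\}$ and $\phi(\infty)=\infty$. So this
case does not occur for polynomials, and the last assertion of Theorem \ref{th:A}
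follows from (a).

Choose $u\in H$ with an infinite orbit and with $\phi^{-n}(u)\notin H$ for all
$n\ge1$. After a constant conjugation, $\infty$ is not in the backward orbit of $u$.
The open disks $D^n:=D_{\phi^{-n}(u)}$, $n\ge0$, are disjoint and have radius $1$, and
$f:D^{n+1}\to D^n$ is a bijective isometry. Fix $N$ such that $D^n$ contains no
critical value of $f$ for $n\ge N$.

Since $f(D^0)=\sP^1$, for $n\ge N$ some component $E^n$ of $f^{-1}(D^n)$ meets $D^0$. It
does not contain $\cS_G$, so $E^n\subset D^0$. By Fact \ref{th:etale}, $E^n$ is an open
disk mapped bijectively onto $D^n$, and in particular $E^n\ne D^0$. Its boundary point
lies in the finite set $f^{-1}(\cS_G)$. So there is $\lambda>0$ such that
$\lambda\le\diam E^n<1$ for all $n\ge N$.

The disks $(f^N|D^N)^{-1}(E^n)\subset D^N$, $n\ge N$, are disjoint and have radii in
$[\lambda,1)$. The $n$-th of them is mapped bijectively onto $D^N$ by $f^{n+1}$. Take
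any $k\ge2$ of them, and restrict the corresponding inverse branches to a closed disk
in $D^N$ that strictly contains these $k$ disks. This gives a finite system of
dimension at least $\log k/\log(1/\lambda)$. Since $k$ is arbitrary, Lemma
\ref{th:lower} gives \eqref{eq:main}. This completes the proof of Theorem \ref{th:A}.
\qed

\section{Examples}\label{sec:examples}

\subsection{Two computations}
For $f(z)=z^2+t^{-1}$, the set $\sJ(f)$ is the attractor of two similarities of ratio
$e^{-1/2}$. So $\delta(f)=2\log2$, and Theorem \ref{th:A} gives the familiar
asymptotics $\dim_HJ(z^2+c)\sim2\log2/\log|c|$ as $c\to\infty$.

For $f(z)=t^{-1}z(z-1)^2$, the critical point $1/3$ escapes, and the critical point $1$
is mapped to the repelling fixed point $0$. So $1\in\sJ(f)$. By the proof of Theorem
\ref{th:A}, a periodic type II Julia point of a polynomial has local degree $>1$ over
its cycle, and so yields a periodic closed disk containing a critical point. There is
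no such disk here, so we are in the case (i).

The preimage of the closed unit disk consists of a disk of radius $e^{-1}$ around $0$
and a disk $B$ of radius $e^{-1/2}$ around $1$. The disk $B$ contains no critical value
of any iterate. For each $k\ge1$, the first return map to $B$ has two branches of
return time $k$, each of ratio $e^{-k/2}$. By the proof of Proposition
\ref{th:exponent}, $\delta(f)$ is the solution of $2\sum_{k\ge1}e^{-ks/2}=1$. Hence
\begin{gather*}
\dim_HJ\bigl(t^{-1}z(z-1)^2\bigr)\sim\frac{2\log3}{\log(1/|t|)}\quad\text{as }t\to0.
\end{gather*}

\subsection{The role of meromorphic dependence}\label{sec:sharp}
Fix a small $t\ne0$, and consider $t^{-1}z(z-1)^2+\epsilon$ as a family in $\epsilon$.
At $\epsilon=0$ the critical point $1$ lands on a repelling fixed point, and it does
not do so persistently. So $\epsilon=0$ is in the bifurcation locus. By \cite{McM00},
there is $\epsilon(t)$ with $|\epsilon(t)|<e^{-1/|t|}$ for which the Julia set has
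Hausdorff dimension $2$. The resulting maps agree with the previous example to all
orders in $t$, and they violate \eqref{eq:main}. So Theorem \ref{th:A} cannot be
extended to arbitrary degenerations with a given non-archimedean limit.

\end{document}
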